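\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Av}{\operatorname{Av}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\NLC}{\mathrm{NLC}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PCA}{\Pi^1_1\text{-}\mathrm{CA}_0}

\title{A Structure Theorem for Labelled Well-Quasi-Ordered Classes of Graphs and Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe all classes of graphs and of permutations which are labelled well-quasi-ordered. Our main result is that each of them can be reached from structures on two vertices by alternating two operations finitely many times: taking the substitution closure, and redefining the edges according to a colouring with boundedly many colours. This proves the conjecture of Daligault, Rao, and Thomass\'e that every $2$-well-quasi-ordered hereditary class of graphs lies in a well-quasi-ordered class $\NLC_k^{\F}$. We also show that no fixed number of alternations suffices, and that the maximal order types of these classes have the same supremum as those of Friedman's trees with the gap condition.
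\end{abstract}

\section{Introduction}\label{sec-intro}

The induced subgraph order has infinite antichains, and the classes known to be free of them have mostly been found one at a time. The proofs, however, tend to share a plan. A typical example is the theorem of Atminas, Brignall, Korpelainen, Lozin, and Vatter~\cite{ABKLV} that the permutation graphs omitting $P_5$ and $K_\ell$ are well-quasi-ordered. They show that the simple permutations concerned lie in the grid class of a forest, and so can be read off from a coloured linear order. They then recover the whole class by the substitution closure. Their paper ends by observing that further progress would call for stronger tools. Arguments of this kind actually deliver \emph{labelled} well-quasi-order, and our main result (Theorem~\ref{thm-main}) is that for this property the two steps are all there is. Repeated finitely often, they account for every labelled well-quasi-ordered class of graphs or permutations.

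We first fix terminology. A \emph{class} of graphs is a set of finite graphs closed under isomorphism and induced subgraphs, and a class of permutations is a set closed under pattern containment. A sequence $x_1,x_2,\dots$ in a quasi-order is \emph{bad} if $x_i\not\le x_j$ whenever $i<j$, and the quasi-order is a \emph{well-quasi-order (wqo)} if it has no infinite bad sequence. When vertices carry labels from a quasi-order $L$, we require an embedding to send each vertex to one whose label is at least as large. A class is \emph{labelled well-quasi-ordered (lwqo)} if its $L$-labelled members are wqo for every wqo $L$. It is \emph{$2$-wqo} if this holds when $L$ is an antichain of size two. We write $[m]=\{1,\dots,m\}$.

For graphs, our result can be stated very concretely. Give each vertex a \emph{tag}, which is a word of length $d$ over $[m]$. Let $\U_{d,m}$ be the class of graphs which can be built from single tagged vertices by the following operations.
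\begin{itemize}
\item Take the disjoint union of two graphs, and add edges between them according to any rule which depends only on the tags.
\item Choose a word $w$ of length less than $d$, and overwrite the last $|w|$ letters of every tag by $w$.
\end{itemize}
We prove in Theorem~\ref{thm-DRT} that \emph{a class of graphs is $2$-wqo if and only if it is contained in some $\U_{d,m}$}. This settles a conjecture made in 2010 by Daligault, Rao, and Thomass\'e~\cite[Conjecture 4]{DRT}, in a stronger form than they proposed. The parameter $d$, which we call the \emph{depth}, is exactly the number of times the two steps above are repeated. For a class of clique-width at most $k$ we may take $d=2k-1$.

\begin{table}[t]
\centering
\small
\begin{tabular}{l|l|l}
depth & graphs & permutations\\ \hline
at most $1$ & cographs, $m$-letter graphs & separables, grid classes of forests\\
at most $2$ & their substitution closures & $\Av(24153,31524,\ell\cdots21)$\\
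finite & \textbf{exactly the $2$-wqo classes} & \textbf{exactly the lwqo classes}
\end{tabular}
\caption{Some familiar classes and their depths. The last row is new.}\label{tab-summary}
\end{table}

Table~\ref{tab-summary} places these results beside earlier ones. Section~\ref{sec-earlier} recalls the conjecture and the work it has prompted, and Section~\ref{sec-tools} introduces depth and the expressions with which we work. The structure theorem is proved in Section~\ref{sec-main}. In Section~\ref{sec-depth} we show that the depth can be arbitrarily large, even for classes omitting a path and a clique. Section~\ref{sec-types} draws consequences for order types and provability, and we close with some questions.

\section{Relabel Functions and Clique-Width}\label{sec-earlier}

Let $\F$ be a set of maps $[k]\to[k]$ which contains the identity and is closed under composition. The class $\NLC_k^{\F}$ consists of the graphs which can be built from single vertices with tags in $[k]$, using the union operation above together with the application of a map from $\F$ to all tags. (Tags are usually called labels, a word we need for another purpose.) Allowing all maps gives the graphs of \emph{NLC-width} at most $k$, introduced by Wanke~\cite{Wanke}. By Johansson~\cite{Johansson}, the NLC-width of a graph lies between half of its clique-width and its clique-width.

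\begin{theorem}[Daligault, Rao, and Thomass\'e~\cite{DRT}]\label{thm-criterion}
The class $\NLC_k^{\F}$ is wqo if and only if, for all $f,g\in\F$, either $\im(f\circ g)=\im f$ or $\im(g\circ f)=\im g$.
\end{theorem}

The same authors conjectured that every $2$-wqo class lies in some $\NLC_k^{\F}$ which is wqo. This would imply that $2$-wqo classes have bounded clique-width, which they posed as a separate conjecture. It would also imply Pouzet's conjecture~\cite{Pouzet} that such classes remain wqo with any finite number of labels. Both consequences were established in 2026. Extending work of Lopez~\cite{Lopez} on linear clique-width, Dumas and Lopez~\cite{DL} proved that $2$-wqo classes of bounded clique-width are lwqo. Duron, M\"ahlmann, and Toru\'nczyk then removed the hypothesis on clique-width.

\begin{theorem}[Duron, M\"ahlmann, and Toru\'nczyk~{\cite[Theorems 1.3 and 1.4]{DMT}}, using~\cite{DL}]\label{thm-DMT}
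Every $2$-wqo class of graphs has bounded clique-width and is lwqo.
\end{theorem}

This is the only substantial result which our structure theorem takes from the literature. The closest earlier work is that of Dumas and Lopez. They represent lwqo classes of bounded clique-width by trees ordered by a variant of the gap embedding, and they characterise these classes as the ones which do not existentially transduce all paths. The containment conjectured in~\cite{DRT} is not among the results of~\cite{DL} or~\cite{DMT}.

Like~\cite{DL,Lopez}, our proof rests on the ideas of Simon's factorisation theorem~\cite{Simon} and Colcombet's version of it for trees~\cite{Colcombet}, which Bonamy and Pilipczuk~\cite{BP} also applied to clique-width. We need only a simple induction on ranks, and we give it in full. The error paths of Section~\ref{sec-main} are a quantifier-free relative of the obstructions in~\cite{DL}. We use them to push a cut outwards until it becomes exact, much as gridlines are propagated in~\cite{ABKLV}. The main new point is Proposition~\ref{prop-quotient}, which identifies quotients that create no long error paths and so allows the induction to continue.

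\section{Structural Tools}\label{sec-tools}

The quotients in our proof are not graphs even when we start with a graph, so we work more generally from the outset. An \emph{alphabet} is a finite set $\Sigma$ with an involution $\sigma\mapsto\sigma^*$. A \emph{structure} $S$ over $\Sigma$ is a nonempty finite set $V(S)$ together with a value $S(u,v)\in\Sigma$ for each ordered pair of distinct vertices, subject to $S(v,u)=S(u,v)^*$. Embeddings are the injections which preserve these values, and $S|W$ denotes the substructure on $W$. A graph is a structure over $\{0,1\}$. A permutation is a structure over $\{<,>\}^2$, in which $S(u,v)$ compares the positions and the values of two entries. Digraphs, tournaments, and posets are covered in the same way. A \emph{family} is any set of structures over one alphabet, and a \emph{class} is a family closed under isomorphism and substructures.

Given a structure $Q$ and structures $S_q$ for $q\in V(Q)$, the \emph{inflation} of $Q$ by these \emph{blocks} is their disjoint union, with value $Q(q,q')$ from every vertex of $S_q$ to every vertex of $S_{q'}$ when $q\ne q'$. The \emph{substitution closure} $\langle\D\rangle$ of a family $\D$ is the smallest family which contains the one-vertex structure and every inflation of a member of $\D$ by members of $\langle\D\rangle$.

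A structure $S$ over $\Sigma$ is an \emph{$m$-reduct} of a structure $S'$ over $\Sigma'$ if they have the same vertex set $V$ and there are maps $c\colon V\to[m]$ and $\varphi\colon[m]\times[m]\times\Sigma'\to\Sigma$ such that
\[
S(u,v)=\varphi\bigl(c(u),c(v),S'(u,v)\bigr)\qquad\text{for all }u\ne v.
\]
We say that the family $\C$ \emph{reduces to} the family $\D$ if, for some $m$, every member of $\C$ is an $m$-reduct of a member of $\langle\D\rangle$. A family has \emph{depth $0$} if its members have at most two vertices. It has \emph{depth at most $d+1$} if it reduces to a family of depth at most $d$.

For example, linear orders form the substitution closure of the two-element chain, so their $m$-reducts have depth at most $1$. These include the $m$-letter graphs of Petkov\v{s}ek~\cite{Petkovsek}. For suitable $m$ they also include the grid class of any forest, by the encoding of Albert, Atkinson, Bouvel, Ru\v{s}kuc, and Vatter~\cite{AABRV}. The decomposition in~\cite{ABKLV} therefore shows that $\Av(24153,31524,\ell\cdots21)$ has depth at most $2$.

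That the substitution closure preserves lwqo is well known; see~\cite{AL} for graphs and~\cite{BV} for permutations. We repeat the argument in our setting.

\begin{proposition}\label{prop-depth-lwqo}
Every family of finite depth is lwqo.
\end{proposition}

\begin{proof}
Families of depth $0$ are lwqo because a product of two wqos is a wqo. The $m$-reducts of an lwqo family are lwqo, since we may pass to a subsequence on which $\varphi$ is constant and record $c$ in the labels.

It remains to show that $\langle\D\rangle$ is lwqo when $\D$ is. Otherwise, for some wqo of labels, there is an infinite bad sequence $S_1,S_2,\dots$ in $\langle\D\rangle$. Following Nash-Williams~\cite{NW}, choose each $S_i$ as small as possible given its predecessors. Only finitely many $S_i$ are single vertices, and each of the others is an inflation of some $Q_i\in\D$ with at least two vertices. The labelled blocks of all these inflations form a wqo, since otherwise a suitable bad sequence of blocks, the first taken from $S_i$ and the rest from later terms, could follow $S_1,\dots,S_{i-1}$, contrary to minimality. Label each vertex of $Q_i$ by its block. As $\D$ is lwqo, some $Q_i$ embeds in a later $Q_j$, and then $S_i$ embeds in $S_j$.
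\end{proof}

We next extend NLC-width to structures. Let $M_k$ be the monoid of all maps $[k]\to[k]$, and let $\Lambda$ be a finite set of \emph{tags} on which $M_k$ acts. A \emph{partial $\Lambda$-expression} for $S$ consists of
\begin{itemize}
\item a rooted tree, drawn with the root at the top, in which each internal node has a left and a right child;
\item an element of $M_k$ on each edge, and a map $J_t\colon\Lambda\times\Lambda\to\Sigma$ at each internal node $t$; and
\item for each vertex of $S$, a leaf which holds it and an initial tag in $\Lambda$.
\end{itemize}
Let $X_t$ be the set of vertices held at or below $t$. For $s$ at or below $t$, let $f_{s,t}$ be the composite of the maps on the path from $s$ up to $t$. The \emph{tag of $v\in X_t$ at $t$} is $\lambda_t(v)=f_{x,t}\,a$, where $x$ is the leaf and $a$ the initial tag of $v$. We require that
\[
S(u,v)=J_t\bigl(\lambda_t(u),\lambda_t(v)\bigr)
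\]
whenever $u$ lies under the left child of $t$ and $v$ under the right. Nothing is required of two vertices in the same leaf. If no leaf holds more than one vertex we speak simply of a \emph{$\Lambda$-expression}. Empty leaves are allowed, so an expression for $S$ restricts to one for any substructure; they can be pruned by composing edge maps. A structure has \emph{width} at most $k$ if it has a $[k]$-expression. For graphs this is NLC-width.

Given a node $s$ and a vertex $v\notin X_s$, let $t$ be the lowest common ancestor of $s$ and the leaf of $v$. Define $\pi_{s,v}\colon\Lambda\to\Sigma$ by $\pi_{s,v}(a)=J_t(f_{s,t}a,\lambda_t(v))$ if $s$ is on the left of $t$, and by $\pi_{s,v}(a)=J_t(\lambda_t(v),f_{s,t}a)^*$ otherwise. The requirement on a pair $u\in X_s$, $v\notin X_s$ is then exactly
\begin{equation}\label{eq-pi}
S(u,v)=\pi_{s,v}(\lambda_s(u)).
\end{equation}
Moreover, if $s'$ is an ancestor of $s$ and $v\notin X_{s'}$, then
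\begin{equation}\label{eq-up}
\pi_{s,v}(a)=\pi_{s',v}(f_{s,s'}a).
\end{equation}

Depth has an exact description in these terms. For a word $w$ over $[m]$ of length at most $d$, let $\rho_w\colon[m]^d\to[m]^d$ overwrite the last $|w|$ letters by $w$. These maps are closed under composition, and
\begin{equation}\label{eq-absorb}
\rho_w\circ\rho_{w'}=\rho_w\qquad\text{whenever }|w|\ge|w'|.
\end{equation}
A \emph{$(d,m)$-overwriting expression} is an expression with tags in $[m]^d$ in which every edge map is of the form $\rho_w$ with $|w|<d$. Thus $\U_{d,m}$ is the class of graphs which have such an expression.

\begin{proposition}\label{prop-overwrite}
For $d\ge1$, a family has depth at most $d$ if and only if, for some $m$, all of its members have $(d,m)$-overwriting expressions.
\end{proposition}

\begin{proof}
We use induction on $d$ in both directions. Suppose that $\C$ reduces to a family $\D$ of depth at most $d-1$. For $m$ large enough, the members of $\D$ have expressions with tags in $[m]^{d-1}$ and edge maps of the form $\rho_w$. This is trivial if $d=1$ and holds by induction otherwise. Let $S$ be an $m$-reduct of $S'\in\langle\D\rangle$ by means of $c$ and $\varphi$. By induction on the size of $S'$, we build a $(d,m)$-overwriting expression for $S$ in which every tag of $v$ begins with $c(v)$. A single vertex presents no difficulty. Otherwise $S'$ is an inflation of some $Q\in\D$ by smaller blocks, and we take an expression for $Q$. If the leaf holding $q$ has initial tag $x\in[m]^{d-1}$, replace it by the expression already built for $S|V(S'_q)$, followed by $\rho_x$. Keep the overwriting maps of $Q$, and replace each $J_t$ by the map $(ix,jy)\mapsto\varphi(i,j,J_t(x,y))$.

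Conversely, take a $(d,m)$-overwriting expression for $S$. The first letter $c(v)$ of the tag of $v$ never changes. Delete the first letter of every tag, and replace $J_t$ by the map sending $(x,y)$ to the $m\times m$ matrix $(J_t(ix,jy))_{i,j}$. This defines a structure $S'$ over the alphabet of such matrices, whose involution transposes a matrix and stars its entries. Since $S(u,v)$ is the $(c(u),c(v))$ entry of $S'(u,v)$, the structure $S$ is an $m$-reduct of $S'$. In the new expression the maps $\rho_w$ with $|w|=d-1$ are constant, so the vertices below such an edge form a block of an inflation. Cutting the tree at these edges shows that $S'$ lies in the substitution closure of the structures with $(d-1,m)$-overwriting expressions if $d>1$, and of the two-vertex structures if $d=1$.
\end{proof}

To apply Theorem~\ref{thm-DMT} to permutations and other structures, we encode them as graphs. Given $S$ over $\Sigma$, the graph $\Gamma(S)$ has a \emph{copy} $(v,\alpha)$ of each vertex $v$ for every \emph{index} $\alpha\in\{0\}\cup(\Sigma\times\{+,-\})$. We join $(v,0)$ to all other copies of $v$, and we join $(u,\sigma,+)$ to $(v,\sigma,-)$ when $u\neq v$ and $S(u,v)=\sigma$. There are no other edges, so $\Gamma(S)$ is $3$-colourable.

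\begin{proposition}\label{prop-width}
Every lwqo class of structures has bounded width.
\end{proposition}

\begin{proof}
Let $\C$ be lwqo. A labelled induced subgraph of $\Gamma(S)$ can be recorded as a labelling of $S$: each vertex lists the labels of its copies, with a new symbol for those which are absent. An embedding of the labelled structures gives an embedding of the labelled graphs. Hence the induced subgraphs of the graphs $\Gamma(S)$ with $S\in\C$ form an lwqo class, and by Theorem~\ref{thm-DMT} they have width at most some $k$.

Fix a $[k]$-expression for $\Gamma(S)$ and a node $t$, and put $Y_t=\{v:(v,0)\in X_t\}$. Call $v$ \emph{broken} if it has copies both inside and outside $X_t$. In that case some edge from $(v,0)$ to $(v,\alpha)$ has exactly one end in $X_t$. The edges between the copies of index $0$ and those of index $\alpha$ form a matching. So once we fix $\alpha$ and which end lies in $X_t$, the ends in $X_t$ have distinct tags at $t$. There are therefore at most $b=4k|\Sigma|$ broken vertices.

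The \emph{trace} of $u\in Y_t$ at $t$ is the list of values $S(u,v)$ for $v\notin Y_t$. If $u$ and $v$ are unbroken, then $S(u,v)$ is determined by $v$ and the tags at $t$ of the copies $(u,\sigma,+)$. Thus there are at most $K=b+k^{|\Sigma|}|\Sigma|^b$ traces at $t$, and we number them. Now use the same tree for $S$, placing $v$ at the leaf of $(v,0)$. Let the tag of a vertex at an internal node record the side on which it lies and the number of its trace at the child on that side. The tag at a node determines the trace at that node, and hence the tag at its parent. The value between vertices on opposite sides of a node is determined by their two traces. Suitable edge maps and maps $J_t$ therefore exist, and $S$ has width at most $2K$.
\end{proof}

\section{Classes Omitting Long Error Paths}\label{sec-main}

In this section we prove that lwqo classes have finite depth. We repeatedly cut the tree of an expression into simpler pieces and pass to quotients. The cuts have to be exact, and the quotients have to inherit our hypothesis. Both matters are governed by a single obstruction.

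A \emph{$p$-test} on a structure $S$ consists of a map $\gamma\colon V(S)\to[p]$ and a map $\psi\colon[p]\times[p]\to\Sigma\cup\{\bot\}$, where $\bot\notin\Sigma$. We regard $\psi(\gamma(u),\gamma(v))$ as a prediction of $S(u,v)$, and for $u\ne v$ we draw an arc $u\to v$ when the prediction is wrong. An \emph{error path} of length $n$ is a sequence of distinct vertices $v_0,\dots,v_n$ with $v_i\to v_{i+1}$ for all $i<n$ and with no arc $v_i\to v_j$ for $j>i+1$. Backward arcs are permitted. Thus a shortest directed path between two sets, within any substructure, is an error path. A family \emph{omits long error paths} if for every $p$ there is a bound on the lengths of the error paths of all $p$-tests on its members.

\begin{proposition}\label{prop-error}
Every lwqo class omits long error paths.
\end{proposition}

\begin{proof}
Otherwise there are error paths of strictly increasing lengths for $p$-tests with the same $p$ and the same $\psi$. Take the substructures on these paths. Label each vertex by its value under $\gamma$ and by whether it is the first vertex, the last, or neither, ordering the labels as an antichain. A labelled embedding preserves arcs, so it would give a directed path from the first vertex of a longer error path to its last vertex in too few steps. The sequence is therefore bad.
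\end{proof}

Now fix a colouring $c\colon V(S)\to[m]$. Two disjoint sets $A$ and $B$ of vertices are \emph{homogeneous} if, for $u\in A$ and $v\in B$, the value $S(u,v)$ depends only on $c(u)$ and $c(v)$. A \emph{$c$-partition} of a set $W$ is a partition $\PP$ of $W$ into nonempty, pairwise homogeneous parts. Its \emph{quotient} is the structure $Q$ on $\PP$ in which $Q(P,P')$ is an $m\times m$ matrix: the $(i,j)$ entry is the common value $S(u,v)$ for $u\in P$ of colour $i$ and $v\in P'$ of colour $j$, and is blank if there is no such pair. The alphabet of $Q$ depends only on $m$ and $\Sigma$.

\begin{lemma}\label{lem-assemble}
Suppose that every $W\subseteq V(S)$ with $|W|\ge2$ has a $c$-partition with at least two parts whose quotient lies in $\D$. Then $S$ is an $m$-reduct of a member of $\langle\D\rangle$.
\end{lemma}

\begin{proof}
Define $S'_W\in\langle\D\rangle$ on $W$ recursively. It is a single vertex if $|W|=1$, and otherwise it is the inflation of the given quotient by the structures $S'_P$, where $P$ runs over the parts. By induction, $S(u,v)$ is the $(c(u),c(v))$ entry of $S'_W(u,v)$ for all distinct $u,v\in W$. Take $W=V(S)$.
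\end{proof}

Arbitrary quotients can create long error paths. For instance, give every vertex of a perfect matching the colour $1$ or $2$, with each edge receiving both colours. Any grouping of the vertices into bichromatic pairs is then a $c$-partition, and the quotient may well be a long directed path. The remedy is to split the parts as far as possible. We call a nonempty set \emph{solid} if it cannot be partitioned into two nonempty homogeneous sets.

\begin{proposition}\label{prop-quotient}
Let $\C$ omit long error paths, and fix $m$. Consider all $S\in\C$, all colourings $c\colon V(S)\to[m]$, and all $c$-partitions of subsets of $V(S)$ into solid parts. The family of their quotients omits long error paths.
\end{proposition}

\begin{proof}
Let $P_0,\dots,P_n$ be an error path for a $p$-test $(\gamma,\psi)$ on such a quotient $Q$, and let $U=P_0\cup\dots\cup P_n$. We lift the test to $S|U$. For $u\in P_i$ put
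\[
\gamma'(u)=\bigl(\gamma(P_i),\,c(P_i),\,c(u)\bigr),
\]
where $c(P_i)$ is the set of colours in $P_i$. This takes at most $p2^mm$ values. For a pair of values $(g,A,a)$ and $(h,B,b)$, predict the $(a,b)$ entry of $\psi(g,h)$ if $\psi(g,h)$ is a matrix whose nonblank entries occupy exactly $A\times B$, and predict $\bot$ otherwise. For $i\ne j$, there is then an arc $P_i\to P_j$ in $Q$ if and only if there is an arc from some vertex of $P_i$ to some vertex of $P_j$.

Within one part $P_i$, the prediction for $(u,v)$ depends only on $c(u)$ and $c(v)$. If a nonempty proper subset $Z$ of $P_i$ sent no arc to $P_i\setminus Z$, then all predictions from $Z$ to $P_i\setminus Z$ would be correct, and these two sets would be homogeneous. As $P_i$ is solid, it must be strongly connected.

Consequently $U$ contains a directed path from $P_0$ to $P_n$, and a shortest one is an error path of $S$. No arc goes from $P_i$ to $P_j$ with $j>i+1$, so this path has length at least $n$. Hence $n$ is bounded in terms of $p$.
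\end{proof}

We can now set up the induction. Fix $k$. The \emph{rank} of an element of $M_k$ is the size of its image in $[k]$, and the rank of the path from $s$ up to $t$ is that of $f_{s,t}$. Note that ranks are always computed in $M_k$, whatever the set $\Lambda$ of tags may be, and that extending a path cannot increase its rank.

For $1\le r\le k$ and $n\ge0$, a partial expression is \emph{$(r,n)$-layered} if some of its edges can be designated as \emph{cuts} so that each path from a leaf to the root contains at most $n$ cuts and each upward path without cuts has rank at least $r$. A family has \emph{type $(r,n)$} if it omits long error paths and there is a finite set $\Lambda$ with an action of $M_k$ such that every member has an $(r,n)$-layered $\Lambda$-expression. Both steps of the induction use the following criterion.

\begin{lemma}\label{lem-criterion}
Let $\C$ omit long error paths, and fix $m$ and $\Lambda$. Suppose that each $S\in\C$ has a colouring $c\colon V(S)\to[m]$ such that, whenever $W\subseteq V(S)$ and $|W|\ge2$, the structure $S|W$ has an $(r,n)$-layered partial $\Lambda$-expression in which
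\begin{enumerate}
\item[(E1)] at least two leaves are nonempty, and
\item[(E2)] vertices with the same leaf and the same colour have the same initial tag.
\end{enumerate}
Then $\C$ reduces to a family of type $(r,n)$.
\end{lemma}

\begin{proof}
Fix $S$ and $W$, and take such a partial expression. By (E2), the sets held by distinct leaves are homogeneous. While some leaf holds a nonempty set which is not solid, split that set into two nonempty homogeneous sets $A$ and $B$, and give the leaf two children holding $A$ and $B$. Put the identity on the two new edges. The process ends with a $c$-partition $\PP$ of $W$ into solid parts, and by (E1) it has at least two parts.

The enlarged tree carries an expression for the quotient. Let $\Lambda'$ be the set of partial maps from $[m]$ to $\Lambda$, on which $M_k$ acts through the values. The initial tag of a part $P$ has domain $c(P)$, and it sends $i$ to the initial tag of the vertices of colour $i$ in $P$. At an old internal node $t$, let $J'_t(a,b)$ have $(i,j)$ entry $J_t(a(i),b(j))$ when $a(i)$ and $b(j)$ are defined. At a node where a set was split into $A$ and $B$, let the $(i,j)$ entry be the common value from colour $i$ in $A$ to colour $j$ in $B$, when $a(i)$ and $b(j)$ are defined and this value exists. All other entries are blank. This is a $\Lambda'$-expression for the quotient. Only identity edges were added, so it is $(r,n)$-layered.

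Let $\D$ be the family of all quotients obtained in this way. It has type $(r,n)$ by Proposition~\ref{prop-quotient}, and $\C$ reduces to it by Lemma~\ref{lem-assemble}.
\end{proof}

The first step removes a bounded number of layers.

\begin{proposition}\label{prop-layers}
Every family of type $(r,n)$ reduces to a family of type $(r,0)$.
\end{proposition}

\begin{proof}
Take an $(r,n)$-layered $\Lambda$-expression for a member $S$. Colour each vertex by the list of its tags at the upper ends of the cuts above it, read from the root downwards. This uses at most $(|\Lambda|+1)^n$ colours.

Given $W$ with $|W|\ge2$, let $t$ be the lowest node with $W\subseteq X_t$. Keep only the subtree at $t$ and the vertices of $W$. Consider each cut in this subtree which has no other cut between it and $t$, and let its lower and upper ends be $s$ and $s'$. Replace the subtree at $s$ by a leaf holding $X_s\cap W$, give each vertex $v$ there the initial tag $\lambda_{s'}(v)$, and put the identity on the edge.

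The tags at the surviving internal nodes are unchanged, so this is a partial expression for $S|W$. Every upward path has the same composite as an old path without cuts, so it is $(r,0)$-layered. Condition (E1) holds by the choice of $t$. Condition (E2) holds because, for the vertices in a new leaf, the initial tag is one fixed coordinate of the colour. Now apply Lemma~\ref{lem-criterion}.
\end{proof}

The second step raises the rank, at the cost of boundedly many layers. Here a colouring with boundedly many colours can no longer record the tags at all cuts, and we have to move vertices around the tree.

\begin{proposition}\label{prop-rank}
For $r<k$, every family of type $(r,0)$ reduces to a family of type $(r+1,n)$ for some $n$.
\end{proposition}

\begin{proof}
Let $\C$ have type $(r,0)$, with tags in $\Lambda$. Put $p=|\Lambda|(|\Sigma|+1)^{|\Lambda|}$, let $R$ bound the lengths of the error paths of $p$-tests on members of $\C$, and put $n=R+1$. Take $S\in\C$ and a $\Lambda$-expression for it in which every upward path has rank at least $r$. Let $c(v)$ be the tag of $v$ at the root, and write $g_s$ for the composite from a node $s$ to the root.

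\emph{Marking the tree.} Mark the root. Working downwards, mark a node $s$ if $f_{s,s^+}$ has rank exactly $r$, where $s^+$ is the nearest marked node strictly above $s$. The cuts are the edges from marked nodes to their parents. A nontrivial upward path without cuts starts at an unmarked node $s$ and is part of the path from $s$ to $s^+$, so it has rank at least $r+1$. A trivial path has rank $k\ge r+1$.

If $s$ is a marked node other than the root, then $g_s=g_{s^+}f_{s,s^+}$ has rank exactly $r$. This has two consequences.
\begin{enumerate}
\item[(a)] If $a,b\in\Lambda$ and $g_sa=g_sb$, then $f_{s,s^+}a=f_{s,s^+}b$.
\item[(b)] If $s'$ is a marked node below $s$, then $g_{s'}\Lambda=g_s\Lambda$.
\end{enumerate}
For (a), the map $g_{s^+}$ is injective on the image of $f_{s,s^+}$ in $[k]$, so $hg_s=f_{s,s^+}$ for some $h\in M_k$. For (b), the map $g_{s'}=g_sf_{s',s}$ has the same rank as $g_s$ and hence the same image in $[k]$, so $g_{s'}h=g_s$ for some $h\in M_k$.

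Now fix $W$ with $|W|\ge2$, and delete all other vertices from the expression. Let $t$ be the lowest node with $W\subseteq X_t$. A marked node strictly below $t$ has \emph{level} $j$ if the path from it to $t$ contains $j$ cuts. We process the nodes of level $n$ one at a time, turning each into a leaf. Throughout, we keep a partial expression for $S|W$ in which each vertex $v$ has tag $c(v)$ at the root and stays under the same child of $t$. The symbols $X_s$, $\lambda_s$, and $\pi_{s,v}$ always refer to the current partial expression.

\emph{Processing a node.} Let $s$ have level $n$, and let $s_1,\dots,s_n=s$ be the nodes of levels $1,\dots,n$ on the path from $t$ to $s$. Choose $\theta\colon\Lambda\to\Lambda$ with $g_s\theta(i)=i$ for all $i\in g_s\Lambda$. By (b),
\begin{equation}\label{eq-theta}
g_s\theta(c(u))=c(u)\qquad\text{for all }u\in X_{s_1}.
\end{equation}
For $v\in X_s$, let $\pi_{s,v}$ denote the constant map $\bot$. Define a $p$-test on $S|W$ by $\gamma(v)=(c(v),\pi_{s,v})$, with prediction $\pi_{s,v}(\theta(c(u)))$ for the pair $(u,v)$. For $v\notin X_s$, this is the value which the pair would receive if $u$ were held at $s$ with tag $\theta(c(u))$.

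We claim that if $2\le j\le n$, $u\in X_{s_j}$, and $u\to v$, then $v\in X_{s_{j-1}}$. By~\eqref{eq-theta}, the tags $\lambda_{s_j}(u)$ and $f_{s,s_j}\theta(c(u))$ are both sent to $c(u)$ by $g_{s_j}$. Since $s_j^+=s_{j-1}$, it follows from (a) that
\[
\lambda_{s_{j-1}}(u)=f_{s,s_{j-1}}\theta(c(u)).
\]
If $v\notin X_{s_{j-1}}$, then~\eqref{eq-pi} and~\eqref{eq-up} give
\[
S(u,v)=\pi_{s_{j-1},v}\bigl(\lambda_{s_{j-1}}(u)\bigr)=\pi_{s,v}\bigl(\theta(c(u))\bigr),
\]
so the prediction is correct and there is no arc. This proves the claim.

Let $Y$ consist of $X_s$ and all vertices reachable from it along arcs. Shortest paths are error paths, so every vertex of $Y$ is reached in at most $R=n-1$ steps. By the claim, $Y\subseteq X_{s_1}$. Replace the subtree at $s$ by a single leaf, move all of $Y$ to this leaf, and give each $u\in Y$ the initial tag $\theta(c(u))$.

The result is again a partial expression. Pairs outside $Y$ are unaffected, pairs inside $Y$ share a leaf, and pairs $u\in Y$, $v\notin Y$ satisfy~\eqref{eq-pi} because no arc leaves $Y$. The tags at the root are unchanged by~\eqref{eq-theta}. All movement takes place under $s_1$, so every vertex stays under the same child of $t$. Finally, the new leaf satisfies (E2), and the other remaining leaves have only lost vertices.

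\emph{Conclusion.} When all nodes of level $n$ have been processed, keep only the subtree at $t$. It is an $(r+1,n)$-layered partial expression for $S|W$. Both children of $t$ still have vertices under them, which gives (E1). Every leaf is either a processed node or an original leaf holding at most one vertex, which gives (E2). The colouring $c$ does not depend on $W$, so Lemma~\ref{lem-criterion} applies.
\end{proof}

\begin{proposition}\label{prop-2k}
A family of width at most $k$ which omits long error paths has depth at most $2k-1$.
\end{proposition}

\begin{proof}
Such a family has type $(1,0)$. Applying Propositions~\ref{prop-rank} and~\ref{prop-layers} alternately, we reach a family of type $(k,0)$ after $2(k-1)$ reductions. There every edge map is a permutation of $[k]$, and so acts bijectively on the tags. Colour each vertex by its tag at the root; this determines its tag at every node above it. For any set $W$ with $|W|\ge2$, the two children of the lowest node $t$ with $W\subseteq X_t$ therefore split $W$ into two nonempty homogeneous sets. By Lemma~\ref{lem-assemble}, one more reduction leads to a family of two-vertex structures.
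\end{proof}

Our main theorem follows. Below, (1) implies (2) by Propositions~\ref{prop-width} and~\ref{prop-error}, (2) implies (3) by Proposition~\ref{prop-2k}, and (3) implies (1) by Proposition~\ref{prop-depth-lwqo}. The equivalence of (3) and (4) is Proposition~\ref{prop-overwrite}.

\begin{theorem}\label{thm-main}
For a class $\C$ of structures, and in particular for a class of graphs or of permutations, the following are equivalent:
\begin{enumerate}
\item[(1)] $\C$ is labelled well-quasi-ordered,
\item[(2)] $\C$ has bounded width and omits long error paths,
\item[(3)] $\C$ has finite depth, and
\item[(4)] for some $d$ and $m$, every member of $\C$ has a $(d,m)$-overwriting expression.
\end{enumerate}
\end{theorem}

For graphs, Theorem~\ref{thm-DMT} allows us to replace (1) by $2$-wqo. Moreover, $\U_{d,m}$ is the class $\NLC_{m^d}^{\F}$ for $\F=\{\rho_w:|w|<d\}$. It is wqo by Theorem~\ref{thm-main}, or alternatively by Theorem~\ref{thm-criterion} and~\eqref{eq-absorb}. We have therefore proved the conjecture of Daligault, Rao, and Thomass\'e.

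\begin{theorem}\label{thm-DRT}
A class of graphs is $2$-wqo if and only if it is contained in $\U_{d,m}$ for some $d$ and $m$. If it is $2$-wqo and has clique-width at most $k$, then we may take $d=2k-1$. In particular, every $2$-wqo class of graphs is contained in a well-quasi-ordered class of the form $\NLC_{k'}^{\F}$.
\end{theorem}

\section{Classes of Large Depth}\label{sec-depth}

The classes studied in~\cite{ABKLV} need only two rounds of substitution. Here we show that no bound is possible in general.

\begin{theorem}\label{thm-unbounded}
For every $d$ there is an lwqo class of graphs, omitting a path and a clique, whose depth is greater than $d$.
\end{theorem}

We prove this by comparing depth with Friedman's gap condition. Let $\T_n$ be the set of finite rooted trees in which each node has a \emph{weight} in $[n]$. A \emph{gap embedding} between two such trees is an injection $\phi$ on nodes which preserves weights and lowest common ancestors, and which satisfies the following condition: if $b$ is a child of $a$, then every node strictly between $\phi(a)$ and $\phi(b)$ has weight at least that of $b$.

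\begin{theorem}[Friedman; see Simpson~\cite{Simpson}]\label{thm-gap}
For every $n$, the set $\T_n$ is wqo under gap embedding. This statement is not provable in the subsystem $\PCA$ of second order arithmetic.
\end{theorem}

A link between relabel functions and gap embeddings was found by Lopez~\cite{Lopez} and developed in~\cite{DL}. Freund~\cite{Freund} has shown that the gap condition arises from iterating a uniform version of Kruskal's theorem, which suggests that $n$ should correspond to depth. The next two propositions confirm this up to an additive constant. A map $e$ between quasi-orders is \emph{reflecting} if $e(x)\le e(y)$ implies $x\le y$.

\begin{proposition}\label{prop-to-trees}
For $d\ge1$, every family of depth at most $d$ has a reflecting map into $\T_{d+2}$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop-overwrite}, there is an $m$ such that each member has a $(d,m)$-overwriting expression, which we take to have no empty leaves. Subdivide the edge above each nonroot node $b$ by a new node $\hat b$. If this edge carried $\rho_w$, give $b$ weight $d-|w|$ and give $\hat b$ weight $d+1$. The root has weight $1$.

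We \emph{decorate} each leaf with its initial tag, each old internal node $t$ with $J_t$, and each node $\hat b$ with $w$ and the side on which $b$ lies. There are finitely many possible decorations. Represent them by pairwise nonisomorphic rooted trees, all of the same size and with all weights equal to $d+2$. Attach to each node, as an extra subtree, the tree representing its decoration.

Let $\phi$ be a gap embedding from the tree made from $S$ to the tree made from $S'$. By the gap condition, $\phi$ sends the tree attached at $x$ into the tree attached at $\phi(x)$. These have the same size, so $\phi$ preserves decorations. In particular, it sends vertices of $S$ to vertices of $S'$ with the same initial tags.

Suppose that $b$ is a child of $a$ in the expression for $S$, along an edge carrying $\rho_w$. The parent of $\phi(\hat b)$ has weight at most $d$, so by the gap condition it is $\phi(a)$. Hence, in the expression for $S'$, the path from $\phi(b)$ up to $\phi(a)$ ends with an edge which carries $\rho_w$ and lies on the same side as $b$. The lower end of each edge of this path is either $\phi(b)$ or lies strictly between $\phi(\hat b)$ and $\phi(b)$, so it has weight at least $d-|w|$. Each edge thus overwrites at most $|w|$ letters, and by~\eqref{eq-absorb} the composite along the path is $\rho_w$. It follows that $\lambda_{\phi(t)}(\phi(v))=\lambda_t(v)$ for every node $t$ of the expression and every $v\in X_t$. Since sides and the maps $J_t$ are also preserved, $\phi$ embeds $S$ in $S'$.
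\end{proof}

\begin{proposition}\label{prop-from-trees}
For every $n$ there are an $m$ and a reflecting map from $\T_n$ into $\U_{n+2,m}$ whose images have bounded clique number.
\end{proposition}

\begin{proof}
Given $T\in\T_n$, we first build a structure $S_T$. It has a vertex for each node of $T$, labelled by the weight of that node. It also has a vertex $e_b$, labelled $0$, for the edge above each nonroot node $b$. Its values record the following, with a neutral value on all other pairs:
\begin{itemize}
\item that a node $a$ is a proper ancestor of a node $b$, together with the least weight on the path from $b$ up to, but not including, $a$;
\item that $a$ is the upper end of the edge $e_b$; and
\item that a node lies in the subtree below the edge $e_b$.
\end{itemize}

An embedding $\phi\colon S_T\to S_{T'}$ which preserves labels also preserves weights and ancestry. It sends distinct edges below $a$ to distinct edges below $\phi(a)$, and the subtrees below them into the subtrees below their images. Thus it preserves lowest common ancestors. If $b$ is a child of $a$, then the least weight recorded for $(a,b)$ is the weight of $b$, so the same is true for $(\phi(a),\phi(b))$. Therefore $\phi$ is a gap embedding.

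Next we give an overwriting expression for $S_T$, with binary words of length $n+2$ as tags. A node vertex has tag $1^{j+1}0^{n+1-j}$, where $j$ is the least weight on the path from it to the root of the subtree built so far. An edge vertex starts with tag $0^{n+1}1$, and later has tag $0^{n+2}$. Suppose that $a$ has weight $j$ and that we have expressions for the subtrees at its children. Join the subtree at each child $b$ to the new vertex $e_b$; the values depend only on the first letters of the tags. Take the union of the results with neutral values. Join this to the vertex $a$, whose tag is $1^{j+1}0^{n+1-j}$; the tags show the required least weights and identify the new edge vertices. Finally, overwrite the last $n+1-j$ letters by zeros, which updates the least weights and clears the last letter.

It remains to pass to unlabelled graphs. Colour each vertex $(v,\alpha)$ of $\Gamma(S_T)$ by $\alpha$ and the label of $v$, and number the possible colours $1,\dots,p$. The vertex $(v,0)$ has exactly one neighbour of each nonzero index, namely the corresponding copy of $v$. Hence a colour-preserving embedding of $\Gamma(S_T)$ in $\Gamma(S_{T'})$ comes from a label-preserving embedding of $S_T$ in $S_{T'}$. Form $G_T$ from $\Gamma(S_T)$ by adding disjoint cliques $Z_1,\dots,Z_p$ with $|Z_i|=4+i$, and joining one vertex of $Z_i$ to all vertices of colour $i$.

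As $\Gamma(S_T)$ is $3$-colourable, every clique of $G_T$ with at least five vertices lies in some $Z_i$. In particular the clique number is $4+p$. An embedding of $G_T$ in $G_{T'}$ must send $Z_p$ onto $Z_p$, then $Z_{p-1}$ onto $Z_{p-1}$, and so on. It therefore sends $\Gamma(S_T)$ into $\Gamma(S_{T'})$ and preserves colours. Thus $T\mapsto G_T$ is reflecting.

To obtain an expression for $G_T$, enlarge the set of letters so that the first letter of each tag also records the colour. Replace each leaf of the expression for $S_T$ by a subtree, with identity edges, holding the copies of its vertex. Then add the vertices of the cliques at the top, each with a first letter of its own. Every adjacency is determined by the first letters and the values of $S_T$. Hence $G_T\in\U_{n+2,m}$, where $m$ depends only on $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-unbounded}]
We may assume that $d\ge1$. Let $\C$ be the class of induced subgraphs of the graphs $G_T$ with $T\in\T_{d+3}$. It has bounded clique number. It lies in some $\U_{d+5,m}$, so it is lwqo. It omits a path by Proposition~\ref{prop-error}, since an induced path is an error path for the test which always predicts a nonedge.

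If $\C$ had depth at most $d$, then Propositions~\ref{prop-to-trees} and~\ref{prop-from-trees} would give a reflecting map $e\colon\T_{d+3}\to\T_{d+2}\subseteq\T_{d+3}$. Let $x$ be a single node of weight $d+3$, which embeds in no member of $\T_{d+2}$. If $e^i(x)\le e^j(x)$ with $i<j$, then $x\le e^{j-i}(x)$, which is impossible. So $x,e(x),e^2(x),\dots$ is an infinite bad sequence, contrary to Theorem~\ref{thm-gap}.
\end{proof}

\section{Order Types}\label{sec-types}

Once a class is known to be wqo, it is natural to ask how far it is from containing an infinite bad sequence. The usual measure is the \emph{maximal order type} $o(P)$ of de Jongh and Parikh~\cite{dJP}, which equals the ordinal rank of the tree of finite bad sequences in $P$. A reflecting map from $P$ to $P'$ sends bad sequences to bad sequences, so it gives $o(P)\le o(P')$. Also $o(\T_n)<o(\T_{n+1})$, because any bad sequence in $\T_n$ may be preceded by a single node of weight $n+1$. Combining these remarks with Theorems~\ref{thm-main} and~\ref{thm-DRT} and the two propositions of Section~\ref{sec-depth}, we obtain an exact ceiling.

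\begin{theorem}\label{thm-types}
Every lwqo class $\C$ of graphs or permutations satisfies $o(\C)<\sup_n o(\T_n)$. This bound is the least possible, even for classes of graphs omitting a path and a clique. If $\C$ is a $2$-wqo class of graphs of clique-width at most $k$, then $o(\C)\le o(\T_{2k+1})$.
\end{theorem}

The map $T\mapsto G_T$ and the expression for $G_T$ are primitive recursive, uniformly in $n$, and the proof of Proposition~\ref{prop-from-trees} uses only induction on finite objects. Within $\PCA$, an infinite bad sequence in $\T_n$ therefore yields one in $\U_{n+2,m}$. Theorem~\ref{thm-gap} now gives an analogue, for induced subgraphs, of the result of Friedman, Robertson, and Seymour~\cite{FRS} on the Minor Theorem.

\begin{theorem}
The statement that $\U_{d,m}$ is well-quasi-ordered for all $d$ and $m$ is not provable in $\PCA$.
\end{theorem}

\section{Concluding Remarks}

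Theorem~\ref{thm-DRT} bounds $d$ in terms of clique-width, but no such bound holds for $m$. Every path has clique-width at most $3$, while each $\U_{d,m}$ omits some path. We do not know the best function of $k$ which can replace $2k-1$, although Theorem~\ref{thm-unbounded} shows that it must be unbounded.

Labels are essential to our results. A class may be wqo without being lwqo, even if it is finitely defined and omits a path~\cite{BEV}, and a wqo class may have unbounded clique-width~\cite{LRZ}. Such classes have infinite depth, and Theorem~\ref{thm-main} does not describe them. What it shows is that any proof of wqo which survives the addition of labels can be replaced by a decomposition of the kind used in~\cite{ABKLV}, repeated finitely often.

Finally, when we decompose a permutation class, the intermediate structures have matrices as their values and are no longer permutations. It would be interesting to know whether they can always be taken to be sets carrying a bounded number of linear orders, with reducts which only sort the colour classes into rows and columns. That would make the geometric grid classes the first level of a hierarchy which is geometric throughout.

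\end{document}
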